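\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\In}{\mathcal{I}}
\newcommand{\Gl}{G_{\mathrm{loc}}}
\newcommand{\la}{\lessapprox}
\newcommand{\eps}{\varepsilon}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Bi}{B_{\mathrm{in}}}
\newcommand{\Bo}{B_{\mathrm{out}}}

\title{Smooth finite time singularity formation:\\ classification of the soliton data}
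\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider solutions of the focusing energy critical wave equation in $\R^{3+1}$ in which finitely many solitons of size $\sim t^\nu$, $\nu>1$, collapse at the origin along distinct geodesics. Kadar constructed such solutions with limited regularity for all velocities, sizes and signs, and smooth ones for special data with $\nu>8$. He also conjectured which data admit a smooth solution. We determine these data, assuming only convergence in the energy norm. This proves the conjecture, once the centres are allowed a shift comparable to the soliton size; we show that this shift is unavoidable. As a consequence, smooth singularities form with every $\nu>1$, and we find all possible numbers of solitons for each $\nu$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

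This paper concerns smooth solutions of
\begin{equation}\label{eq:nlw}
P[\phi]:=\Box\phi+\phi^5=0,\qquad \Box=-\partial_t^2+\Delta,
\end{equation}
in the cone $\M=\{0<t\le T,\ |x|\le t\}\subset\R^{3+1}$ that become singular at its tip. Smoothness always includes the lightcone $|x|=t$. The ground state is $W=(\frac13+|x|^2)^{-1/2}$. We write its signed, rescaled and translated copies as
\[
Q[q,\xi](x)=q\big(q^4/3+|x-\xi|^2\big)^{-1/2},\qquad q\neq0,\quad \xi\in\R^3 .
\]
This soliton has size $q^2$ and tail $q/|x|$, and we call $q$ its charge.

\emph{Soliton data} consist of an exponent $\nu=2p>1$ and, for $j=1,\dots,J$, distinct velocities $|z_j|<1$, charges $a_j\ne0$ and shifts $\zeta_j\in\R^3$. Let $u_j=(1-|z_j|^2)^{-1/2}(1,z_j)$, and let $(t_j,x_j)$ be the boosted coordinates in which $u_j=(1,0)$. We say that a solution $\phi\in C^\infty(\M)$ of \eqref{eq:nlw}, for some $T>0$, \emph{realises} the data if
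\begin{equation}\label{eq:conv}
\|\nabla_{t,x}(\phi-U)(t)\|_{L^2(|x|<t)}+\|(\phi-U)(t)\|_{L^6(|x|<t)}\to0,\qquad
U=\sum_jQ[a_jt_j^p,\zeta_jt_j^\nu](x_j),
\end{equation}
as $t\to0$. The following is a first form of our result. Throughout, $\N=\{1,2,\dots\}$.

\begin{theorem}\label{thm:rough}
Let $\nu>1$. There are data with exponent $\nu$ and $J$ solitons that are realised by a smooth solution if and only if
\[
J\ge3,\qquad\text{or}\quad J=2,\ \nu\in(1,2)\cup2\N,\qquad\text{or}\quad J=1,\ \nu\in2\N .
\]
If $\nu\notin2\N$, given velocities and charges are realised, with suitable shifts, if and only if
\begin{equation}\label{eq:balance}
p\,a_j+\sum_{k\neq j}\frac{e^{pd_{jk}}}{\sinh d_{jk}}\,a_k=0\quad\text{for all }j,\qquad
\cosh d_{jk}=\frac{1-z_j\cdot z_k}{\sqrt{(1-|z_j|^2)(1-|z_k|^2)}} .
\end{equation}
For fixed velocities, only finitely many $\nu\notin2\N$ occur. If $\nu\in2\N$ and $J\le\nu/2$, all velocities and charges are realised, with suitable shifts.
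\end{theorem}

Whenever data are realised, they are realised by a type II solution with Cauchy data in $C_c^\infty(\R^3)$.

\emph{Overview of the introduction:} Section~\ref{s:history} reviews earlier work and Section~\ref{s:geom} describes the reduced dynamics. The full classification is stated in Section~\ref{s:main}, and its proof is outlined in Section~\ref{s:ideas}.

\subsection{Singularity formation: construction versus classification}\label{s:history}

Singular solutions of \eqref{eq:nlw} with bounded energy norm resolve into solitons in the radial case \cite{DKM}, and along a sequence of times in general \cite{DJKM}. Radial examples with one soliton of size $t^\nu$ are due to Krieger, Schlag and Tataru \cite{KST}. All $\nu>1$ were reached in \cite{KS}, and oscillating rates in \cite{DHKS}. These constructions give only finite regularity across the lightcone.

For smooth solutions the rates are expected to be rigid. Jendrej \cite{Jen} bounded the speed of radial singularities whose asymptotic profile is regular. Classifications for a single soliton in other dispersive models appear in \cite{Kim,JKKK}. Smooth singularities for the four dimensional equation were constructed by Hillairet and Rapha\"el \cite{HR}.

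\paragraph{Many body problems.}
The closest work is that of Kadar \cite{Kad}, which builds on \cite{Kad24}. He constructs multi-soliton singularities of regularity $C^{\nu/2-}$ for all velocities, charges and $\nu>1$. His main theorem also gives smooth ones for special data with $\nu>8$, and he obtains smooth ones with few solitons for even $\nu$. The condition \eqref{eq:balance} is his, and he solves it for $\nu\in(1,2)\cup(8,\infty)$. In \cite[Conjecture 1.1]{Kad} he proposes that this condition, with an extra term coming from a smooth free wave, characterises smooth singularity formation. His construction addresses sufficiency, and necessity is left open.

More recently, Collot and Li \cite{CL} constructed a smooth collapse of two solitons in four dimensions. Concentric bubbles for \eqref{eq:nlw} do not exist in the radial class \cite{Shen}, but do exist with sign-changing profiles \cite{CHS}. We know of no earlier necessary condition on the soliton data of a smooth collapse.

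\subsection{Geometric setup}\label{s:geom}

Write $r_j=|x_j|$, $D_j=\partial_{t_j}$ and $\nabla_j=\nabla_{x_j}$. The vectors $u_j$ lie in hyperbolic space, at mutual distances $d_{jk}$. From a distance $\simeq t$, a soliton $Q[q_j(t_j),\xi_j(t_j)](x_j)$ looks like a point charge. Its field $q_j(t_j+r_j)/r_j$ is smooth across the lightcone. The $j$-th soliton therefore feels the field
\begin{equation}\label{eq:Psi}
\Psi_j=\sum_{k\ne j}\frac{q_k(t_k+r_k)}{r_k}
\end{equation}
of the others, together with a smooth background $\psi$. We will show that the leading order dynamics is
\begin{equation}\label{eq:reduced}
q_j'(\tau)+(\psi+\Psi_j)(\tau u_j)=0,\qquad m_*\xi_j''(\tau)=4\pi q_j(\tau)\,\nabla_j(\psi+\Psi_j)(\tau u_j),
\end{equation}
where $m_*=\frac13\int|\nabla W|^2=\sqrt3\pi^2/4$. At $\tau u_j$ we have $t_k+r_k=e^{d_{jk}}\tau$ and $r_k=\tau\sinh d_{jk}$. So the first equation is a delay equation, of the kind known for waves with point interactions \cite{KP}.

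Let $M(p)$ be the matrix with $M_{jj}=p$ and $M_{jk}=e^{pd_{jk}}/\sinh d_{jk}$ for $k\neq j$. For $q_j=a_j\tau^p$ we find
\begin{equation}\label{eq:M}
\begin{gathered}
q_j'+\Psi_j(\tau u_j)=(M(p)a)_j\tau^{p-1},\qquad \nabla_j\Psi_j(\tau u_j)=f_j\tau^{p-2},\\
f_j:=\sum_{k\ne j}(\coth d_{jk}-p)M_{jk}(p)\,a_k\,e_{jk},
\end{gathered}
\end{equation}
where $e_{jk}$ is the value of $x_j/r_j$ at $u_k$.

\subsection{Main result}\label{s:main}

\begin{theorem}[Classification]\label{thm:main}
For any soliton data the following are equivalent.
\begin{itemize}
\item[(a)] The data are realised by a solution $\phi\in C^\infty(\M)$.
\item[(b)] There is a solution $\psi$ of \eqref{eq:nlw}, smooth in a full neighbourhood of the origin, such that for all $j$, as $\tau\downarrow0$,
\begin{align}
\psi(\tau u_j)&=-(M(p)a)_j\,\tau^{p-1}+o(\tau^{p-1}),\label{eq:b1}\\
\nabla_j\psi(\tau u_j)&=\Big(\frac{m_*\nu(\nu-1)}{4\pi a_j}\zeta_j-f_j\Big)\tau^{p-2}+o(\tau^{p-2}).\label{eq:b2}
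\end{align}
\end{itemize}
More precisely, for each such $\phi$ there is such a $\psi$, and for each such $\psi$ there is such a $\phi$, with
\begin{equation}\label{eq:outer}
\phi=\psi+\sum_j\frac{a_j(t_j+r_j)^p}{r_j}+o(t^{p-1})\quad\text{on }\{\min_j r_j\ge ct\},\text{ for every }c>0 .
\end{equation}
Every $\phi$ in (a) satisfies $t^p(\phi-U)\to0$ uniformly. The solution constructed from (b) extends to a smooth solution on $(0,T]\times\R^3$ with bounded support and bounded $\dot H^1\times L^2$ norm.
\end{theorem}

A \emph{wave polynomial} is a polynomial in $(t,x)$ annihilated by $\Box$.

\begin{corollary}[Kadar's conjecture]\label{cor:conj}
\begin{itemize}
\item[(i)] If $\nu\notin2\N$, the data are realised if and only if $M(p)a=0$ and $m_*\nu(\nu-1)\zeta_j=4\pi a_jf_j$ for all $j$.
\item[(ii)] Fix any $\nu>1$, velocities and charges. The following are equivalent.
\begin{itemize}
\item They are realised, with some shifts, by a smooth solution with $t^{1-p+\epsilon}\phi(t,tz)\to0$ for all $\epsilon>0$ and all $|z|<1$, $z\notin\{z_j\}$.
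\item There is a homogeneous wave polynomial $\psi_0$ of degree $p-1$ (meaning $\psi_0=0$ if $p\notin\N$) with $(M(p)a)_j+\psi_0(u_j)=0$ for all $j$.
\end{itemize}
\end{itemize}
\end{corollary}

\begin{remark}[Reading of the conjecture]
Part (ii) is \cite[Conjecture 1.1]{Kad}, with $a_j=\sigma_j\boldsymbol\lambda_j^{-1/2}$ and with the interaction sign computed in \cite[Lemma 5.1]{Kad}. The conjecture is phrased with a smooth free wave of size $t^{p-1}$. Such a wave extends smoothly through the origin, and $\psi_0$ is its Taylor term of degree $p-1$. We take a singularity forming solution to be one that converges in energy, as in \cite[Theorem 1.1 and Proposition 1.1]{Kad}.
\end{remark}

\begin{remark}[Shifts]
The shifts occur in the construction of \cite[Lemma 5.3]{Kad}, but are not displayed in the statements there. They cannot be omitted. For $J=2$ and $1<\nu<2$, equation \eqref{eq:balance} has solutions while $f_j\ne0$, so the conjecture would be false with $\zeta_j=0$.
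\end{remark}

\begin{remark}[Scope]
We assume no rate in \eqref{eq:conv} and no bound on higher derivatives as $t\to0$. We do not treat solitons whose sizes are not asymptotic to multiples of a common power of $t$, or whose centres leave the geodesics by much more than their size.
\end{remark}

\subsection{Ideas of the proof}\label{s:ideas}

\emph{From smoothness to conormality.} The main step of (a)$\Rightarrow$(b) shows that $\phi$ varies on the time scale $t$, although the solitons have the much shorter time scale $t^\nu$. A weighted form of Rauch's argument \cite{Rau} first turns \eqref{eq:conv} into a pointwise bound. We then estimate $K$ derivatives at once, for each large $K$. At high order the solitons interact weakly. Near one soliton, the remainder vanishes to second order in the time frequency, and this makes the nonlinear terms small.

\emph{The reduced system.} Once $\phi$ is conormal, the strong Huygens principle shows that sources at much larger times contribute only a polynomial, up to a small error. This produces $\psi$ and \eqref{eq:reduced}.

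\emph{One linear estimate for both directions.} The dynamics near a soliton enters only through Lemma~\ref{lem:liouville}, an $L^\infty$ estimate proved by compactness, in the spirit of \cite{Sim,PQS}. Its frequency localisation is the one in Wiener's lemma; see \cite{BG} for Wiener algebra methods for waves with a potential.

\emph{Existence.} We need (b)$\Rightarrow$(a) for every $\nu>1$ and for backgrounds that may be much larger than $t^{p-1}$, so we give a complete proof. As in \cite{KST,Kad}, we alternate between two model problems to obtain an error $O(t^\infty)$. The use of the null coordinate $t_j+r_j$, and of duality to solve the linearised equation, is taken from \cite{Kad}. No result of that paper is used.

\paragraph{Overview:} Sections~\ref{s:setup} and~\ref{s:model} contain the notation and the model problems. Sections~\ref{s:ansatz}--\ref{s:nonlin} prove (b)$\Rightarrow$(a), and Sections~\ref{s:reg} and~\ref{s:nec} prove the converse. Section~\ref{s:config} derives Corollary~\ref{cor:conj} and Theorem~\ref{thm:rough}.

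\section{Geometric and analytic setup}\label{s:setup}

Fix soliton data and put $\kappa=\min\{1,(\nu-1)/2\}$ and $V=5W^4$. We decrease $T<1$ whenever needed. The cutoff $\chi$ is smooth and radial, with values in $[0,1]$; it equals $1$ for $|\cdot|\le1$ and $0$ for $|\cdot|\ge2$. We use three classical facts.

\begin{itemize}
\item[(F1)] If $\|(\phi_0,\phi_1)\|_{\dot H^1\times L^2}+\|E\|_{L^1L^2}\le\eta$ and $\eta$ is small, then $P[\phi]=E$ has a global solution with these data and $\|\nabla_{t,x}\phi\|_{L^\infty L^2}+\|\phi\|_{L^5L^{10}}\lesssim\eta$. Smoothness persists, and the solution agrees with any smooth solution with the same data and source in a domain of dependence \cite{SS,KM}.
\item[(F2)] The kernel of $\Delta+V$ in $\dot H^1$ is spanned by $(\frac12+y\cdot\nabla)W$ and $\nabla W$ \cite{Rey}.
\item[(F3)] Let $\mathcal R_\lambda$ have kernel $e^{i\lambda|x-y|}/(4\pi|x-y|)$, with $\lambda\in\R\setminus\{0\}$. Then $f=\mathcal R_\lambda Vf$ has no nonzero bounded solution \cite{Kato,Agm}. As $\mathcal R_\lambda V$ is compact, $1-\mathcal R_\lambda V$ is invertible on $L^\infty(\R^3)$.
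\end{itemize}

\subsection{Conormal functions}

In $\M$ we have $t_j\simeq t$ and $r_j\simeq|x-tz_j|$. Let $\rho=t^\nu+\min_jr_j$ and $\D_j=\{r_j\le c_0t_j\}$, where $c_0$ is so small that these sets are disjoint and avoid the lightcone. \emph{Away from the solitons} means on $\M\cap\{\rho\ge ct\}$, for every $c>0$.

We write $f\la w$ if $|f|\le C_\epsilon t^{-\epsilon}w$ for every $\epsilon>0$. We write $f\in\Oc(w)$ if, for all $k$ and $\alpha$,
\[
D_j^k\nabla_j^\alpha f\la t^{-k}\rho^{-|\alpha|}w\ \text{ in }\D_j,\qquad \partial^\alpha f\la t^{-|\alpha|}w\ \text{ away from the solitons}.
\]
For functions of $\tau$ alone this means $f^{(k)}\la\tau^{-k}w$.

On an interval of length $\ell$, let $\|f\|$ be the supremum norm and $[f]_K=\|f^{(K)}\|+\ell^{-K}\|f\|$. The Landau--Kolmogorov inequality gives
\begin{equation}\label{eq:LK}
\|f^{(k)}\|\lesssim\|f\|^{1-k/K}[f]_K^{k/K},\qquad [fg]_K\lesssim[f]_K\|g\|+\|f\|[g]_K .
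\end{equation}
The same holds on balls intersected with the cone. In particular, if $f\la\tau^\gamma$ and $|\tau^Kf^{(K)}|\lesssim_K\tau^{-C}$ with $C$ independent of $K$, then $f\in\Oc(\tau^\gamma)$. We refer to this as \emph{interpolation}. It also applies to $D_j$ derivatives at fixed $x_j$, and to all derivatives away from the solitons.

\emph{Parameters} are functions $q_j\in\Oc(\tau^p)$ and $\xi_j\in\Oc(\tau^\nu)$ with $q_j=a_j\tau^p+o(\tau^p)$ and $\xi_j=\zeta_j\tau^\nu+o(\tau^\nu)$. Given parameters, we define $\Psi_j$ by \eqref{eq:Psi} and set
\[
Q_j=Q[q_j(t_j),\xi_j(t_j)](x_j),\qquad \chi_j=\chi\Big(\frac{4(x_j-\xi_j)}{c_0t_j}\Big),\qquad \Gamma_j[q]=\int_0^1q'(t_j+\sigma r_j)\dd\sigma .
\]
Thus $\Gamma_j[q]=(q(t_j+r_j)-q(t_j))/r_j$. With $\tilde r_j=(r_j^2+t_j^{2\nu})^{1/2}$ we have
\begin{equation}\label{eq:tail}
Q_j\in\Oc(t^p/\tilde r_j),\qquad Q_j-q_j(t_j)/\tilde r_j\in\Oc(t^{3p}/\tilde r_j^{2}).
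\end{equation}

\subsection{Unit size coordinates}

A \emph{window} is given by $j$, a small time $\tau$, and constants $q_0$, $\xi_0$ with $|q_0|\simeq\tau^p$ and $\xi_0=O(\tau^\nu)$. Its coordinates are
\[
s=(t_j-\tau)/q_0^2,\qquad y=(x_j-\xi_0)/q_0^2 .
\]
We put $L=\tau/q_0^2\simeq\tau^{1-\nu}$, so that $\tau^{2p}\simeq\tau/L$. If $\phi$ solves \eqref{eq:nlw}, then so does $\Phi=q_0\phi$ in the variables $(s,y)$. A dot denotes $\partial_s$.

In a window we label solitons by charge and dipole moment. For $\theta=(q,m)$ near $\theta_0=(1,0)$, put
\[
Q_\theta=Q[q,m/q]=W+(\theta-\theta_0)\cdot Z+R_\theta,\qquad Z=(Z_0,\vec Z)=\partial_\theta Q_\theta|_{\theta_0}.
\]
Then $(\Delta+V)Z=0$, $\vec Z=-\nabla W$, $|Z_0|\lesssim\jy^{-1}$ and $\int VZ_0=4\pi$. The first two terms of the expansion $Q_\theta=q/|y|+m\cdot y/|y|^3+O(|y|^{-3})$ are linear in $\theta$. Hence
\begin{equation}\label{eq:R}
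|\partial_\theta^k\partial_y^\alpha R_\theta|\lesssim\jy^{-3-|\alpha|},\qquad R_{\theta}=\partial_\theta R_{\theta}=0\ \text{ at }\theta_0 .
\end{equation}
We fix $Y\in C_c^\infty(\{|y|<1\};\R^4)$ such that the matrix $\langle Z,Y\rangle_{L^2}$ is the identity.

\subsection{The propagator}

Let
\[
GF(t,x)=\frac1{4\pi}\int\frac{F(t+|x-y|,y)}{|x-y|}\dd y .
\]
This operator is positive and Lorentz invariant, it commutes with derivatives, and $\Box GF=-F$. If $|F|$ is bounded by a function that is static in some frame, then $|GF|$ is bounded by the Newtonian potential of that function.

For $\varphi\in C^\infty(\M)$ we have $\varphi=\varphi_{\rm free}-G\Box\varphi$. Here the source is set to zero for $t>T$, and $\varphi_{\rm free}$ is a free wave, smooth on $\R^{3+1}$. A smooth source supported in $t\ge T/2$ contributes a free wave that is smooth near the origin. For statements about $t\to0$ we therefore cut sources off smoothly in $t$, without further mention.

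Fix $C_0$ such that the future lightcone of any $(t,x)\in\M$ meets the sets $\D_j$ only at times $t'<C_0t/4$. Let $\Gl$ be the part of $G$ with $t'\le C_0t$. Comparison with Newtonian potentials gives
\begin{equation}\label{eq:newton}
\Gl[\rho^{-\gamma}]\lesssim
\begin{cases}t^{2-\gamma},&0\le\gamma<2,\\ t^{\nu(2-\gamma)},&2<\gamma<3,\\ t^{\nu(3-\gamma)}\rho^{-1},&\gamma>3.\end{cases}
\end{equation}

\section{Model operators}\label{s:model}

\subsection{Self similar region}

\begin{lemma}[Huygens]\label{lem:huygens}
Let $\gamma>-1$ and $F\in C^\infty(\M)$.
\begin{itemize}
\item[(a)] If $F\in\Oc(t^{\gamma-2})$ away from the solitons, there is a wave polynomial $\mathsf p$ with $GF-\Gl F-\mathsf p\la t^\gamma$.
\item[(b)] If $F\in\Oc(t^{\gamma-1}/\rho)$, then $w=GF-\mathsf p\in\Oc(t^\gamma)$, and $w-w(t_ju_j)\in\Oc(t^{\gamma-1}\rho)$ in $\D_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Split $F=\sum F_n$ smoothly, with $2^{-n}\le t\le2^{2-n}$ on the support of $F_n$. At points with $C_0t\le2^{2-n}$, the integral $GF_n$ does not meet the sets $\D_j$. There $GF_n$ is a free wave, smooth up to the origin, and $|\partial^kGF_n|\lesssim_\epsilon2^{-n(\gamma-k-\epsilon)}$.

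Let $\mathsf p_n$ collect its Taylor terms at the origin of degree less than $\gamma$, and let $\mathsf p=\sum\mathsf p_n$. We sum the Taylor remainders over $2^{2-n}\ge C_0t$, and the $\mathsf p_n$ over the other $n$. This gives
\[
\sum_{2^{2-n}\ge C_0t}\partial^kGF_n-\partial^k\mathsf p\la t^{\gamma-k}\qquad(k\ge0).
\]
Only boundedly many of these terms enter $\Gl F$, and they contribute $\la t^\gamma$. For the other $n$ we have $GF_n=\Gl F_n$. This proves (a).

For (b) it remains to treat $2^{-n}\simeq t$. If a piece of $F_n$ is supported away from the solitons, we put all derivatives on it. For a piece $F'$ supported in $\D_j$, let $w'=GF'$. Commuting with $D_j$ and differentiating the kernel gives
\[
D_j^kw'\la t^{\gamma-k},\qquad \nabla_jD_j^kw'\la t^{\gamma-1-k}\int_{|y|\lesssim t}\frac{\dd y}{(t^\nu+|y|)|x_j-y|^2}\la t^{\gamma-1-k}.
\]
Further derivatives follow from $\Delta_jw'=D_j^2w'-F'$, by interior elliptic estimates on balls of radius $\simeq\tilde r_j$.
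\end{proof}

\begin{lemma}[Delay equation]\label{lem:delay}
Let $(\mathcal Tq)_j=\tau q_j'(\tau)+\sum_{k\ne j}q_k(e^{d_{jk}}\tau)/\sinh d_{jk}$. For each $h\in\Oc(\tau^\gamma)$ with values in $\R^J$ there is $q\in\Oc(\tau^\gamma)$ with $\mathcal Tq=h$ for small $\tau$.
\end{lemma}

\begin{proof}
Cut off $h$ for large $\tau$. Then $\hat h(z)=\int h\,\tau^{-z-1}\dd\tau$ is holomorphic for $\operatorname{Re}z<\gamma$ and decays rapidly on vertical lines. We have $\mathcal T(\tau^za)=\tau^zM(z)a$, and $M(z)=z+O(1)$ in vertical strips. So $\det M$ has finitely many zeros in each strip, and none with $\gamma-\epsilon_0<\operatorname{Re}z<\gamma$ if $\epsilon_0$ is small. Take
$q=\frac1{2\pi i}\int_{\operatorname{Re}z=\gamma-\epsilon}\tau^zM(z)^{-1}\hat h(z)\dd z$, which does not depend on $\epsilon\in(0,\epsilon_0)$.
\end{proof}

\subsection{Compact regions}

Let $X_\gamma=\jy^\gamma L^\infty(\R^3)$.

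\begin{lemma}\label{lem:ell}
Let $\gamma\in(0,1)\cup(1,2)$. If $f\in X_\gamma$ and $\langle f,Y\rangle=0$, then $\|f\|_{X_\gamma}\lesssim\|(\Delta+V)f\|_{X_{\gamma-2}}$. For $\gamma\in(0,1)$ and $F\in X_{\gamma-2}$, the equation $(\Delta+V)f=F$ has such a solution if and only if $\int F\nabla W=0$.
\end{lemma}

\begin{proof}
Subtract from the Newtonian kernel its Taylor polynomial in $x$ of degree $\lfloor\gamma\rfloor$. This gives a right inverse $X_{\gamma-2}\to X_\gamma$ of $\Delta$. Hence $\Delta$, on its natural domain, has index $1$ for $\gamma<1$ and index $4$ for $\gamma>1$. The potential is a compact perturbation.

Expand an element of the kernel of $\Delta+V$ in spherical harmonics. In degrees $0$ and $1$ the regular solutions are the components of $Z$. In degree $k\ge2$ the regular solution does not decay, by (F2), so it grows like $|y|^k$. Thus the kernel is spanned by $Z$, which gives the estimate. For $\gamma<1$ the cokernel has dimension $3$, and integration by parts shows that $\nabla W$ annihilates the range.
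\end{proof}

Let $\mathcal B_\ell=\{|s|\le20\ell,\ |y|\le2\ell\}$ and $\chi_\ell=\chi(y/\ell)$. For $w\in C^\infty(\mathcal B_\ell)$ we define its \emph{incoming part}, for $|s|\le16\ell$, by
\[
\In w=w+G[\chi_\ell\Box w]=(1-\chi_\ell)w-G\big[[\Delta,\chi_\ell]w\big].
\]
The second expression shows that
\begin{equation}\label{eq:IR}
|R|+\jy|\nabla R|\lesssim\ell^2\jy^{-3}\quad\Longrightarrow\quad|\In R|\lesssim\ell^{-1}.
\end{equation}

\begin{lemma}[Linearised dynamics]\label{lem:liouville}
Consider a sequence $\ell\to\infty$ and smooth functions $w=b(s)\cdot Z+e$ on $\mathcal B_\ell$, with $b=(b_0,\vec b)$ and $\langle e(s),Y\rangle=0$. Assume that, uniformly,
\begin{gather*}
|e|+|\dot b_0|+|\ddot b|+\ell^{-2}|b|\lesssim1,\qquad \In w=o(1),\\
|(\Box+V)w|\le o(1)\big(\jy^{-5/2}+\jy^{-2}/\log\ell\big).
\end{gather*}
Then $\sup_{|y|\le2\ell}|e(0,y)|+|\dot b_0(0)|+|\ddot b(0)|\to0$.
\end{lemma}

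\begin{proof}
The assumptions give $w=G[\chi_\ell Vw]+o(1)$. Since $Z$ is the Newtonian potential of $VZ$, this reads
\begin{equation}\label{eq:e}
e(s,x)=G[\chi_\ell Ve]+\frac1{4\pi}\int\chi_\ell VZ(y)\cdot\frac{b(s+|x-y|)-b(s)}{|x-y|}\dd y+o(1).
\end{equation}
As $\int\chi_\ell V\vec Z=0$, the identity is unchanged if we add a constant to $b_0$ and an affine function to $\vec b$.

\emph{Step 1: the limit.} Take any times $|s_\ell|\le5\ell$, translate them to $0$, and normalise $b(0)=0$ and $\partial_s\vec b(0)=0$. Along a subsequence, $b\to b^\infty$ in $C^1_{\rm loc}$ and $e\to e^\infty$ weak-$*$. By dominated convergence, \eqref{eq:e} passes to the limit. Thus $w^\infty=b^\infty\cdot Z+e^\infty$ satisfies $w^\infty=G[Vw^\infty]$ on $\R^{3+1}$.

\emph{Step 2: the limit vanishes.} Fix $\lambda\ne0$ and $0<\eta<|\lambda|$. Convolve $w^\infty$ in $s$ with a Schwartz function whose frequencies lie within $\eta$ of $\lambda$, and call the result $e^{i\lambda s}f$. Since $e^\infty$ and $\ddot b^\infty$ are bounded, so is $f$. Bernstein's inequality gives $\|\partial_sf\|_\infty\lesssim\eta\|f\|_\infty$. As $V\in L^1$,
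\[
\big|(1-\mathcal R_\lambda V)f(s)\big|\le\int V(y)\frac{|f(s+|x-y|,y)-f(s,y)|}{4\pi|x-y|}\dd y\lesssim\eta\|f\|_\infty .
\]
By (F3), $f=0$ for small $\eta$. So $w^\infty$ has only the time frequency $0$, and so does $b^\infty=\langle w^\infty,Y\rangle$.

The bounded functions $e^\infty$, $\dot b_0^\infty$ and $\ddot b^\infty$ are therefore independent of $s$, and $(\Delta+V)e^\infty=\partial_s^2\vec b^{\,\infty}\cdot\vec Z$. Lemma~\ref{lem:ell} gives first $\partial_s^2\vec b^{\,\infty}=0$ and then $e^\infty=0$. Now the limit of \eqref{eq:e} gives $\dot b_0^\infty=0$. Hence $b^\infty=0$.

\emph{Step 3: local uniform convergence.} The integral in \eqref{eq:e} tends to zero locally uniformly. Let $V_\Lambda=V1_{|y|\le\Lambda}$. Iterating \eqref{eq:e} gives, locally uniformly,
\[
e=G[V_\Lambda g]+O(\Lambda^{-2})+o(1),\qquad g=G[V_\Lambda e].
\]
By the energy estimate, $g$ is bounded in $H^1_{\rm loc}(\R^{3+1})$. It tends to zero weakly, hence in $L^2_{\rm loc}$. The fundamental theorem of calculus in $s$ then gives $\int_{|y|\le\Lambda}g(s+|x-y|,y)^2\dd y\to0$, locally uniformly in $(s,x)$. By Cauchy--Schwarz, $G[V_\Lambda g]\to0$ locally uniformly. Letting $\Lambda\to\infty$, the same holds for $e$. Finally, $\ddot b=\langle e,(\Delta+V)Y\rangle+o(1)$.

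The times $s_\ell$ were arbitrary. So $\dot b_0,\ddot b\to0$ uniformly for $|s|\le5\ell$, and $e\to0$ uniformly for such $s$ and bounded $y$.

\emph{Step 4: large $x$.} Take $s=0$ and $|x|\le2\ell$ in \eqref{eq:e}. The first term tends to zero uniformly, by Step 3 and the decay of $V$. The function $r\mapsto(b(r)-b(0))/r$ has Lipschitz constant $o(1)$ on $[0,4\ell]$, and $|y|VZ\in L^1$. So we may replace $|x-y|$ by $|x|$ in the second term. What remains is bounded by $C\sup_{[0,4\ell]}|\dot b_0|=o(1)$.
\end{proof}

\subsection{Projection onto the translations}

Given parameters, let $\Pi_j[\phi](\tau)=\int_{t_j=\tau}\chi_jP[\phi]\,\nabla_jQ_j\dd x_j$.

\begin{lemma}[Force]\label{lem:force}
Let $\psi$ be a smooth solution near the origin. Suppose that $\phi=\psi+Q_j+v$ in $\D_j$, with $|v|+t^2|D_j^2v|\la t^{p-1}$ and $\psi+v\la t^{-2}\rho^{3/2}$.
\begin{itemize}
\item[(a)] If $v=\Gamma_j[q_j]+\Psi_j+\tilde v$ with $|\tilde v|+t^2|D_j^2\tilde v|\la t^{p-1+\kappa}$, then
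\[
\Pi_j[\phi]-m_*\xi_j''+4\pi q_j\nabla_j(\psi+\Psi_j)(\tau u_j)\la\tau^{\nu-2+\kappa}.
\]
\item[(b)] Let $\alpha>0$. If $\xi_j$ is changed by $\tilde\xi\in\Oc(\tau^{\nu+\alpha})$ and $v$ by $\Oc(t^{3p-2+\alpha})$, then $\Pi_j[\phi]$ changes by $m_*\tilde\xi''$, up to an error $\la\tau^{\nu-2+\alpha+\kappa}$.
\end{itemize}
\end{lemma}

\begin{proof}
We drop the index $j$, except on $\chi_j$. Put $\eps=\psi+v$ and $\mathcal N=\phi^5-\psi^5-Q^5-5Q^4\eps$. Since $(\Delta+5Q^4)\nabla Q=0$,
\[
\Pi=-\int\chi_jD^2Q\,\nabla Q-\int Q^5\nabla(\chi_j\psi)+\int\big(v[\Delta,\chi_j]-\chi_jD^2v\big)\nabla Q+\int\chi_j\mathcal N\nabla Q .
\]
By parity about $\xi$, the first term equals $\frac13\xi''\int\chi_j|\nabla Q|^2+\frac13q'\xi'\int\chi_j\partial_q|\nabla Q|^2$. As $\int|\nabla Q|^2=3m_*$ for all $q$, this is $(m_*+c_1)\xi''+c_2\xi'$, where $|c_1|+\tau|c_2|\la\tau^{\nu-1}$ and $c_1,c_2$ do not depend on $\xi$.

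Since $\int Q^5=4\pi q$, the second term is $-4\pi q\nabla\psi(\tau u)+O(\tau^{3p}+\tau^{5p-3})$. Since $v\la|Q|$ and $\psi$ is bounded, we have $\mathcal N\la|Q|^3\eps^2+|Q|$. So the fourth term is $\la\tau^{2\nu-3}+\tau^\nu$.

In the third term we may replace $\nabla Q$ by $q\nabla r^{-1}$ and recentre $\chi_j$ at $x=0$, at a cost $\la\tau^{2\nu-3}$. In case (a), the radial function $\Gamma$ then contributes nothing, and $\tilde v$ contributes $\la\tau^{\nu-2+\kappa}$. Since $D^2\Psi=\Delta\Psi$ and $\Delta r^{-1}=-4\pi\delta$, integration by parts shows that $\Psi$ contributes $-4\pi q\nabla\Psi(\tau u)$. This proves (a).

For (b), the first term is linear in $\xi$. The second changes by $O((\tau^p+\tau^{5p-3})|\tilde\xi|)$, as one sees in coordinates centred at $\xi$. The third changes by $\la\tau^{2\nu-3+\alpha}$. In the fourth, $Q$ changes by $\la t^\alpha|Q|$, $\nabla Q$ by $\la t^{p+\alpha}\rho^{-2}$, and $\eps$ by $\la t^\alpha\min\{|Q|,t^{-2}\rho^{3/2}\}$. So the change of this term obeys the earlier bound with an extra factor $\tau^\alpha$.
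\end{proof}

\section{Approximate solution}\label{s:ansatz}

In Sections~\ref{s:ansatz}--\ref{s:nonlin} we fix $\psi$ as in Theorem~\ref{thm:main}(b). An \emph{ansatz} is a function $\phi=\psi+\sum_jQ_j+v$, built from parameters $(q,\xi)$, such that
\[
v\in\Oc(t^{p-1}),\qquad \eps_j:=\phi-Q_j\in\Oc(t^{-2}\rho^{3/2})\ \text{ in }\D_j .
\]
A \emph{correction of order $\alpha$} changes each of $q_j,\xi_j,v,\eps_j$ by $t^\alpha$ times an element of its class. Let $\tilde\Gamma_j$ be defined like $\Gamma_j$, with $\tilde r_j$ in place of $r_j$.

\begin{prop}\label{prop:ansatz}
There are $\alpha_1>0$ and an ansatz $\phi_A$ with $P[\phi_A]\in\Oc(t^\infty)$ and $|\eps_j|\lesssim t^{-2}\rho^{3/2}$, such that
\[
q_j-a_j\tau^p\in\Oc(\tau^{p+\alpha_1}),\quad \xi_j-\zeta_j\tau^\nu\in\Oc(\tau^{\nu+\alpha_1}),\quad v-\sum_j\tilde\Gamma_j[a_j\tau^p]\in\Oc(t^{p-1+\alpha_1}).
\]
\end{prop}

The rest of this section is the proof. Put $\varsigma=\kappa/(\nu-1)\le\frac12$, and define two classes of errors,
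\[
\mathrm I_\alpha=\Oc(t^{p-2+\alpha}\rho^{-1}),\qquad \mathrm{II}_\alpha=\Oc\big(t^{p-2+\alpha}\rho^{-1}(t^\nu/\rho)^\varsigma\big).
\]
Then $\mathrm I_{\alpha+\kappa}\subset\mathrm{II}_\alpha\subset\mathrm I_\alpha$, and the first two classes agree away from the solitons. For any ansatz,
\[
P[\phi]=\Box v-\sum_jD_j^2Q_j+\mathcal J,\qquad \mathcal J=\phi^5-\psi^5-\sum_jQ_j^5 .
\]
In $\D_j$ we expand $(Q_j+\eps_j)^5$, using $\eps_j-\psi\in\Oc(t^{p-1})$ and $\psi\in\Oc(1)$. This gives
\[
\mathcal J\in\Oc(t^{4p-2}\rho^{-5/2}+t^p\rho^{-1})\subset\mathrm{II}_0 .
\]
The same expansion shows that a correction of order $\alpha$ changes $\mathcal J$ by an element of $\mathrm{II}_\alpha$.

For $q\in\Oc(\tau^\gamma)$ we have
\begin{equation}\label{eq:Gamma}
\tilde\Gamma_j[q]-q'(t_j)\in\Oc(t^{\gamma-2}\tilde r_j),\qquad \Box\tilde\Gamma_j[q]-q''(t_j)/\tilde r_j\in\Oc(t^{\gamma-2+\nu}\tilde r_j^{-2}).
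\end{equation}
The first statement is immediate, and it implies the second where $r_j\le t^\nu$. Where $r_j\ge t^\nu$, use $\Box\Gamma_j[q]=q''/r_j$ and $\tilde\Gamma_j[q]-\Gamma_j[q]\in\Oc(t^{\gamma-2+2\nu}/r_j)$.

\subsection{First iteration}

Let $\alpha_0=\lfloor p\rfloor+1-p>0$. Since $\psi$ is smooth, the remainders in \eqref{eq:b1} and \eqref{eq:b2} lie in $\Oc(\tau^{p-1+\alpha_0})$ and $\Oc(\tau^{p-2+\alpha_0})$. By Lemma~\ref{lem:delay}, the first equation of \eqref{eq:reduced} has a solution $q=a\tau^p+\Oc(\tau^{p+\alpha_0})$. Integrating the second equation twice from $0$ gives $\xi_j=\zeta_j\tau^\nu+\Oc(\tau^{\nu+\alpha_0})$.

Take $v=\sum_j\tilde\Gamma_j[q_j]$. Expanding about $x_j=0$ and using \eqref{eq:tail}, \eqref{eq:Gamma} and \eqref{eq:b2}, we find
\begin{equation}\label{eq:match}
\eps_j=q_j'(t_j)+(\psi+\Psi_j)(t_ju_j)+\Oc(t^{p-2}\rho+\rho^2).
\end{equation}
The explicit terms cancel, so we have an ansatz $\phi_0$. By \eqref{eq:tail} and \eqref{eq:Gamma}, $P[\phi_0]\in\mathrm{II}_0$. By Lemma~\ref{lem:force}(a) and interpolation, $\Pi_j[\phi_0]\in\Oc(\tau^{\nu-2+\kappa})$.

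\subsection{Induction}

Suppose that an ansatz satisfies, for some $\alpha\ge0$,
\begin{equation}\label{eq:ind}
P[\phi]\in\mathrm{II}_\alpha,\qquad \Pi_j[\phi]\in\Oc(\tau^{\nu-2+\alpha+\kappa}).
\end{equation}
In three steps we obtain \eqref{eq:ind} with $\alpha'=\alpha+\kappa$.

\emph{Compact regions.} Choose $c_j(t_j)\in\R^3$ so that $\chi_jP[\phi]-c_j\cdot\nabla_j(Q_j^5)$ is orthogonal to $\nabla_jQ_j$. Then $c_j\in\Oc(\tau^{3\nu-2+\alpha'})$, so $c_j\cdot\nabla_j(Q_j^5)\in\mathrm I_{\alpha'}$. In the variable $y=(x_j-\xi_j)/q_j^2$, Lemma~\ref{lem:ell} with $\gamma=1-\varsigma$ solves
\[
(\Delta_j+5Q_j^4)w_j=-\chi_jP[\phi]+c_j\cdot\nabla_j(Q_j^5),\qquad w_j\in\Oc\big(t^{p-2+\alpha}\rho\,(t^\nu/\rho)^\varsigma\big).
\]
Here time derivatives at fixed $y$ commute with the solution operator, and derivatives in $y$ are controlled by interior estimates.

Adding $\sum\chi_jw_j$ to $v$ is a correction of order $\alpha$, and $w_j\in\Oc(t^{p-1+\alpha'})$. In $\D_j$, any ansatz has $\phi^4-Q_j^4\in\Oc(t^{3p-2}\rho^{-3/2}+1)\subset\Oc(t^{-2})$. So $D_j^2w_j$, the cutoff terms and the remaining potential and nonlinear terms all have the size of $t^{-2}w_j$. They lie in $\mathrm I_{\alpha'}$, and so does $(1-\sum\chi_j^2)P[\phi]$. The new error is therefore in $\mathrm I_{\alpha'}$.

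\emph{Scale modulation.} Lemma~\ref{lem:huygens}(b) gives $w\in\Oc(t^{p-1+\alpha'})$ with $\Box w=-P[\phi]$. Lemma~\ref{lem:delay} gives $\tilde q\in\Oc(\tau^{p+\alpha'})$ with $(\mathcal T\tilde q)_j=-\tau w(\tau u_j)$. We add $\tilde q$ to $q$, and $w+\sum\tilde\Gamma_j[\tilde q_j]$ to $v$. As in \eqref{eq:match}, $\eps_j$ changes by $\Oc(t^{p-2+\alpha'}\rho)$, so this is a correction of order $\alpha'$. The function $Q_j$ changes by $\tilde q_j/\tilde r_j+\Oc(t^{3p+\alpha'}\tilde r_j^{-2})$. By \eqref{eq:Gamma}, the new error lies in $\mathrm{II}_{\alpha'}$.

\emph{Position modulation.} Now $\Pi_j[\phi]\in\Oc(\tau^{\nu-2+\alpha'})$. Integrate $m_*\tilde\xi_j''=-\Pi_j[\phi]$ twice from $0$, and add $\tilde\xi_j\in\Oc(\tau^{\nu+\alpha'})$ to $\xi_j$. Each $Q_j$ changes by $\Oc(t^{3p+\alpha'}\tilde r_j^{-2})$. This is a correction of order $\alpha'$, and the error stays in $\mathrm{II}_{\alpha'}$. Lemma~\ref{lem:force}(b) and interpolation give \eqref{eq:ind} with $\alpha'$.

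\medskip
Borel summation of the corrections to $q$, $\xi$ and $v$ gives $\phi_A$, with $\alpha_1=\min\{\alpha_0,\kappa\}$. It remains to check that the bound on $|\eps_j|$ holds without the factor $t^{-\epsilon}$. The parameters of $\phi_0$ are pure powers up to terms of higher order. Hence the bounds for $\phi_0$ and $P[\phi_0]$, and so for the first $w_j$, have no such loss. All later corrections have positive order.\qed

\section{Linear estimate}\label{s:lin}

Extend $\phi_A$ and $E=P[\phi_A]$ separately to smooth functions supported in $|x|\le2t$, using a fixed extension operator in the variable $x/t$. Then $|\phi_A|\lesssim t^{p-1}+1$ outside $\M$, all derivatives of $\phi_A$ are polynomially bounded, and $\|E(t)\|_{H^k}=O(t^\infty)$ for all $k$. Let $V_A=5\phi_A^4$ and $\Lin=\Box+V_A$.

Choose a positive function $\mathfrak n(t)$ with $-1\le t\mathfrak n'\le0$ that tends to infinity as $t\to0$, so slowly that
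\[
\|E(t)\|_{H^2}\lesssim\varpi(t)^2,\qquad \varpi(t):=\exp\Big(-\int_t^1\mathfrak n(t')\frac{\dd t'}{t'}\Big).
\]
The weight $\varpi$ is increasing, and $\varpi=O(t^\infty)$.

\begin{prop}\label{prop:lin}
There are $T,C>0$ such that $\sup t^{2\nu}\varpi|\varphi|\le C\sup\varpi|\Lin\varphi|$ for all $\varphi\in C_c^\infty((0,T)\times\R^3)$.
\end{prop}

\begin{proof}
In this proof $o(1)$ refers to $T\to0$.

\emph{Step 1: decomposition.} For each $j$ and $\tau$ we use the window with $q_0=q_j(\tau)$ and $\xi_0=\xi_j(\tau)$, and we put $\ell=L/\mathfrak n(\tau)$. The amplitude of $\varphi$ is not rescaled. On $\mathcal B_\ell$ the weight is comparable to its value $\varpi_0$ at $\tau u_j$. There $q_0Q_j=Q_{\theta(s)}$, with $|\theta-\theta_0|\lesssim1/\mathfrak n$ and $|\theta^{(k)}|\lesssim L^{-k}$. Write
\[
\varphi=b(s)\cdot\partial_\theta Q_{\theta(s)}+e,\qquad \langle e,Y_{\theta(s)}\rangle=0,\qquad Y_\theta(y)=Y\big((y-m/q)/q^2\big).
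\]
This splitting does not depend on the window. Let $\mathsf b(t_j)$ be the coefficient with respect to the unscaled charge and dipole moment. Then $b_0=\mathsf b_0/q_0^2$ and $\vec b=(\vec{\mathsf b}-\xi_0\mathsf b_0)/q_0^4$, so
\[
|\dot b_0|+|\ddot b|\simeq\mathsf m_j:=|\mathsf b_0'|+t_j^\nu|\mathsf b_0''|+|\vec{\mathsf b}''| .
\]
Call $\{r_j\le t_j/(2\mathfrak n(t_j))\}$ the $j$-th tube. Let $\Bi$ be the supremum of $\varpi(|e|+\mathsf m_j)$ over the tubes, and $\Bo$ the supremum of $\varpi|\varphi|$ outside them. We normalise $\Bi+\Bo=1$.

For $k=1,2$ and small $t$ we have $-\partial_t\big((t/\mathfrak n)^k/\varpi\big)\ge\frac12(t/\mathfrak n)^{k-1}/\varpi$. Integrating $\mathsf m_j$ from times at which $\varphi$ vanishes, we obtain on $\mathcal B_\ell$
\begin{equation}\label{eq:bbound}
|b_0|+|\dot b|+\ell^{-1}|b|\lesssim\ell\Bi/\varpi_0,\qquad\text{and hence}\qquad|e|\lesssim1/\varpi_0 .
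\end{equation}
In particular $t^{2\nu}\varpi|\varphi|\lesssim1$. So if the proposition fails, there is a sequence with $T\to0$ and $\sup\varpi|\Lin\varphi|\to0$. We assume this from now on.

In the window, the rescaled potential satisfies $|V_A-5Q_\theta^4|\lesssim L^{-2}\jy^{-3/2}+\tau^{4p}$, by Proposition~\ref{prop:ansatz}. Also $|b\cdot\partial_\theta Q_\theta|\lesssim\ell^2\jy^{-2}/\varpi_0$. Therefore
\begin{equation}\label{eq:H}
V_A\varphi=b\cdot\partial_\theta(Q_\theta^5)+Ve+H,\qquad \varpi_0|H|\le o(1)\jy^{-5/2}+C\tau^2\jy^{-2}.
\end{equation}

\emph{Step 2: outside the tubes.} We have $\varphi=G[V_A\varphi]+o(1)/\varpi$. Outside the tubes, $V_A\lesssim\mathfrak n^4t^{4p-4}+1$. As $4p>2$, sources there contribute $o(1)/\varpi$.

Let $X$ be a point outside the $j$-th tube, and take the window with $\tau=(t_j+r_j)(X)$. The future cone of $X$ meets that tube only where $\chi_\ell=1$, and on this cone $|s|\le|y|+O(1)$. The spatial window coordinate $x$ of $X$ satisfies $|x|\gtrsim\ell$, and $\varpi_0\ge\varpi(X)$.

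By \eqref{eq:bbound}, the first term of \eqref{eq:H} equals $b(0)\cdot VZ+O(\ell\jy^{-4}\Bi/\varpi_0)$ on the cone, for $|y|\le2\ell$. The Newtonian potential of $VZ$ is $Z$. The other two terms contribute $O(\ell^{-1/2}+\tau^2\log\ell)/\varpi_0$. Thus
\begin{equation}\label{eq:far}
\varpi(X)\big|G[\chi_\ell V_A\varphi](X)\big|\lesssim\frac{\ell}{|x|}\Bi+o(1).
\end{equation}
It follows that $\Bo\lesssim\Bi+o(1)$, so $\Bi\gtrsim1$.

\emph{Step 3: inside the tubes.} Choose a window in which $\Bi$ is nearly attained at $s=0$. Put $R=b\cdot\partial_\theta R_\theta$ and $w=\varphi-R=b\cdot Z+e$. Since $\Delta R=b\cdot VZ-b\cdot\partial_\theta(Q_\theta^5)$, equation \eqref{eq:H} gives
\[
(\Box+V)w=\partial_s^2R-H+q_0^4\Lin\varphi .
\]
By \eqref{eq:R} and \eqref{eq:bbound}, $\varpi_0|\partial_s^2R|\lesssim\mathfrak n^{-1}\jy^{-3}$. So the whole right hand side obeys the bound for $H$.

Next, in the original variables, $\In\varphi=G[(1-\chi_\ell)(V_A\varphi-\Lin\varphi)]$. This integral does not see the $j$-th tube. For the other tubes, \eqref{eq:far} applies with $\ell/|x|\lesssim1/\mathfrak n$. Together with \eqref{eq:IR}, this gives $\varpi_0\In w=o(1)$.

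Finally, $\partial_s^2e=\Delta e+O(1/\varpi_0)$. So $\varpi_0e$ and its first two $s$ derivatives are bounded in $H^{-2}(|y|<2)$. Hence $\varpi_0\langle e,Y\rangle=\varpi_0\langle e,Y-Y_\theta\rangle$ tends to zero in $C^2$. After moving $\langle e,Y\rangle\cdot Z$ from $e$ to $b\cdot Z$, Lemma~\ref{lem:liouville} applies to $\varpi_0w$. It gives $\Bi\to0$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:solve}
There are constants $C,C_1$, independent of small $T$, with the following property. If $F$ is supported in $|x|\le2t$ and $\|F(t)\|_{H^2}\le t^{2\nu}\varpi$, then $\Lin u=F$ has a solution on $(0,T)\times\R^3$, supported in $|x|\le2t$, with $\|u(t)\|_{H^2}\le Ct^{-C_1}\varpi$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:lin}, the functional $\Lin\varphi\mapsto\int F\varphi$ is bounded for the norm $\sup\varpi|\cdot|$. The Hahn--Banach theorem gives a measure $u$ with $\Lin u=F$ and $\int\varpi^{-1}\dd|u|\lesssim1$.

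Since $\varpi=O(t^\infty)$, the extension of $u$ by zero solves the equation across $t=0$. So $u$ is the forward solution of $\Box u=F-V_Au$, and it has the stated support. Finite measures on $\R^3$ belong to $H^{-2}$, so the energy estimate bounds $\|u(t)\|_{H^{-1}}$ by $Ct^{-2\nu}\varpi$. Now apply three times the estimate
\begin{equation}\label{eq:Hk}
\|u(t)\|_{H^{k+1}}\lesssim\int_0^t\|\Box u(t')\|_{H^k}\dd t' .
\end{equation}
Each application costs a fixed power of $t$.
\end{proof}

\section{Nonlinear solutions}\label{s:nonlin}

\begin{proof}[Proof of Theorem~\ref{thm:main}, (b)$\Rightarrow$(a)]
Let $\mathcal N(u)=(\phi_A+u)^5-\phi_A^5-V_Au$, and put
\[
\|u\|_*=\sup_{t<T}t^{C_1}\varpi^{-1}\|u(t)\|_{H^2},\qquad \|F\|_{**}=\sup_{t<T}t^{-2\nu}\varpi^{-1}\|F(t)\|_{H^2}.
\]
As $T\to0$ we have $\|E\|_{**}\to0$. Since $H^2$ is an algebra and $\varpi=O(t^\infty)$, we also have $\|\mathcal N(u)-\mathcal N(u')\|_{**}\le o(1)\|u-u'\|_*$ on the unit ball.

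Let $u_0=0$. Use Corollary~\ref{cor:solve} to solve $\Lin u_1=-E$, and then $\Lin(u_{n+1}-u_n)=\mathcal N(u_{n-1})-\mathcal N(u_n)$. For small $T$ the sequence converges to a solution of $\Lin u=-E-\mathcal N(u)$. By \eqref{eq:Hk} and induction on $k$, the function $u$ is smooth and all its derivatives are $O(t^\infty)$.

Thus $\phi=\phi_A+u$ is a smooth solution in $\M$. A function in $\Oc(t^{p+\alpha_1}/\rho)$ has norm $\la t^{\alpha_1}$ in \eqref{eq:conv}, and one in $\Oc(t^{p-1}+1)$ has norm $\la t^{p-1/2}+t^{1/2}$. So Proposition~\ref{prop:ansatz} gives \eqref{eq:conv}. It also gives \eqref{eq:outer}.

To extend $\phi$, let $\tilde\phi=(1-\sum\chi_j)\phi$. Its error $P[\tilde\phi]$ is supported in the sets $\D_j$ and is $\la t^{p-3}+t^{-2}$. For small $T$ it is therefore small in $L^1((0,T);L^2)$. The data of $\tilde\phi$ at $t=T$ have a $C_c^\infty$ extension of small energy. By (F1), $\tilde\phi$ extends to a smooth function on $(0,T]\times\R^3$ with the same error and small energy norm. Adding $\sum\chi_j\phi$ gives the required extension of $\phi$.
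\end{proof}

\section{Regularity of smooth singularities}\label{s:reg}

In this section and the next, $\phi\in C^\infty(\M)$ is any solution satisfying \eqref{eq:conv}.

\subsection{Pointwise bound}

\begin{prop}\label{prop:point}
We have $|\phi|\lesssim t^p/\rho+1$, and $t^p(\phi-U)\to0$ uniformly as $t\to0$.
\end{prop}

\begin{proof}
Let $\delta$ be the supremum over $t\le T$ of the norm in \eqref{eq:conv}, and let $h=t^{\nu/4}\rho^{-3/4}+\rho^{-1/4}$. By \eqref{eq:newton},
\begin{equation}\label{eq:h5}
|U|+G[h^5]\lesssim t^p/\rho+1\lesssim h .
\end{equation}
Here the part $t'\ge C_0t$ of $G[h^5]$ is bounded by $\int_t^1\sigma(\sigma^{5(\nu-3)/4}+\sigma^{-5/4})\dd\sigma\lesssim t^{p-1}+1$.

Fix $t_*>0$ and let $S=\sup_{t\ge t_*}|\phi|/h$, which is finite. Let $X=(t,x)$ with $t\ge t_*$. We write
\[
4\pi G[\phi^5](X)=\int\frac{\dd\sigma}\sigma\int_{\Sigma_\sigma}\phi^5,\qquad \Sigma_\sigma=\{(t+\sigma,y):|y-x|=\sigma\},
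\]
and split the integral at $\sigma=c\rho(X)$, with $c$ small.

\emph{Near part.} We have $|U|+\rho|\nabla_{t,x}U|\lesssim\rho^{-1/2}$. So the data of $\phi$ on the ball that closes this part of the cone have norm $\lesssim\eta:=c^{1/2}+\delta$. Extend them to $\R^3$ and apply (F1). The energy flux through the cone then bounds $\bar\phi(y)=\phi(t+|y-x|,y)$, continued outside the ball by the extended data, by $C\eta$ in $\dot H^1$. By the Sobolev and Hardy inequalities,
\[
\int\frac{\bar\phi^4}{|y-x|}\dd y\le\|\bar\phi\|_{L^6}^3\Big\|\frac{\bar\phi}{|y-x|}\Big\|_{L^2}\lesssim\eta^4 .
\]
The near part is therefore at most $C\eta^4Sh(X)$.

\emph{Far part.} We use $|\phi|^5\lesssim|U|^5+(\phi-U)^4|\phi|$. The trace inequality on balls gives
\begin{equation}\label{eq:trace}
\int_{\Sigma_\sigma}(\phi-U)^4\lesssim\delta^4 .
\end{equation}
The cone crosses the $j$-th geodesic transversally, at some $\sigma=\sigma_j$. So $\rho\gtrsim\min_j|\sigma-\sigma_j|$ on $\Sigma_\sigma$, and $\rho\simeq\sigma$ for $\sigma\ge C_0t$. For $0<\gamma<1$ we have $\int_R^\infty\sigma^{-1}|\sigma-\sigma_j|^{-\gamma}\dd\sigma\lesssim R^{-\gamma}$. It follows that $\int_{c\rho(X)}^{T-t}\sigma^{-1}\sup_{\Sigma_\sigma}h\dd\sigma\le C_ch(X)$. With \eqref{eq:h5}, the far part is at most $(C+C_c\delta^4S)h(X)$.

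The free wave is bounded. Choosing $c$ and then $T$ small, we obtain $S\le C_T+S/2$, uniformly in $t_*$. Thus $|\phi|\lesssim h$, and \eqref{eq:h5} improves this to the first claim.

For the second claim it now suffices to consider points with $\rho\lesssim t^\nu$. In a window at such a point, with $q_0=a_j\tau^p$ and $\xi_0=\zeta_j\tau^\nu$, we have $\Phi=G[\Phi^5]+o(1)$. By the first claim, the region $|y|\ge\Lambda$ contributes $O(\Lambda^{-3})+o(1)$. On $|y|\le\Lambda$, the trace inequality and \eqref{eq:conv} let us replace $\Phi$ by $q_0U$, at a cost $o(1)$. Finally, $q_0U\to W=G[W^5]$ locally uniformly.
\end{proof}

The energy estimate on the balls $|x|<t$ bounds $\nabla_{t,x}\phi$ in $H^k$ by a constant plus the time integral of $\|\phi^5\|_{H^k}$. By induction on $k$, Proposition~\ref{prop:point} and the equation give the crude bounds
\begin{equation}\label{eq:crude}
|\partial^k\phi|\lesssim t^{-C_k}.
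\end{equation}

\subsection{Estimates near one soliton}

Fix $K\ge3$. We now use windows with $q_0=a_j\tau^p$ and $\xi_0=\zeta_j\tau^\nu$, and we put $\ell=L|\log\tau|^{-3}$. We work in the region $|s|\le L/|\log\tau|$, $|y|\le2\ell$, and $o(1)$ refers to $\tau\to0$. By Proposition~\ref{prop:point}, $\Phi\to W$ uniformly there, and
\[
|\Phi|\lesssim h:=\jy^{-1}+\tau^p\lesssim\jy^{-1/2}.
\]
The inverse function theorem gives $\theta(s)=(q(s),m(s))=\theta_0+o(1)$ with
\[
\Phi=Q_\theta+\eps,\qquad\langle\eps,Y\rangle=0 .
\]
Here $\theta$ is a fixed smooth function of $\langle\Phi(s),Y\rangle$. Let $\mathcal V=\sum_{i=0}^4\Phi^iQ_\theta^{4-i}-V$, so that $\Phi^5-Q_\theta^5=(V+\mathcal V)\eps$. Then
\begin{equation}\label{eq:calV}
|\mathcal V|+h^3|\eps|\le o(1)\jy^{-3}+C\tau^{4p}\le o(1)\jy^{-2}.
\end{equation}
The equation can be written in either of the forms
\begin{equation}\label{eq:two}
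(\Delta+V+\mathcal V)\eps=\partial_s^2\Phi,\qquad (\Box+V)\big((\theta-\theta_0)\cdot Z+\eps\big)=\partial_s^2R_\theta-\mathcal V\eps .
\end{equation}
We measure the top order derivatives by
\[
n(s)=\sup_{|y|\le2\ell}|\partial_s^K\eps|+|q^{(K+1)}|+|\theta^{(K+2)}| .
\]

\begin{lemma}\label{lem:tame}
Let $N\ge L^{-K-1/2}$, and suppose that $n\lesssim N$ on an interval $I$ of length $40\ell$. Put $\omega=N^{1/(K+2)}$ and $\omega_0=N^{1/(K+1)}$. Then on $I$
\begin{gather}
|q^{(k)}|\lesssim\omega_0^k,\qquad|\theta^{(k)}|=o(\omega^k)\qquad(1\le k\le K+1),\label{eq:t1}\\
|\eps|\lesssim\omega^2\jy^{3/2},\label{eq:t2}\\
|\partial_s^{K+2}R_\theta|+|\partial_s^K(\mathcal V\eps)|\le N\big(o(1)\jy^{-5/2}+C\tau^2\jy^{-2}\big).\label{eq:t3}
\end{gather}
\end{lemma}

\begin{proof}
The lower bound on $N$ gives
\begin{equation}\label{eq:om}
\omega,\ \omega_0\ge L^{-1+1/(2K+2)}\gg\ell^{-1}.
\end{equation}
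So \eqref{eq:t1} follows from \eqref{eq:LK} and $\theta-\theta_0=o(1)$. With \eqref{eq:R}, it gives the bound on $\partial_s^{K+2}R_\theta$.

The estimate \eqref{eq:t2} follows from $|\eps|\lesssim\jy^{-1/2}$ if $\omega\ge1$ or $|y|\ge1/\omega$. Suppose that $\omega<1$ and $|y|\le4/\omega$. At fixed $y$ we have $[\eps]_K\lesssim\omega^K\jy^{-1/2}$. So \eqref{eq:LK} and \eqref{eq:t1} give $|\partial_s^2\Phi|\lesssim\omega^2\jy^{-1/2}$. The first equation in \eqref{eq:two} and the interior gradient estimate then give $|[\Delta,\chi(\omega y)]\eps|\lesssim\omega^{5/2}$. Apply Lemma~\ref{lem:ell} with $\gamma=3/2$ to $\chi(\omega y)\eps$, and absorb $\mathcal V$ using \eqref{eq:calV}. This proves \eqref{eq:t2}.

For the last estimate we fix $y$ and take norms over $I$. By \eqref{eq:LK},
\[
\|\partial_s^K(\mathcal V\eps)\|\lesssim\big(\|\mathcal V\|+h^3\|\eps\|\big)N+h^3\|\eps\|S,\qquad S=\|\partial_s^KQ_\theta\|+\ell^{-K}h .
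\]
The first term is acceptable by \eqref{eq:calV}, since $\tau^{4p}\simeq\tau^2L^{-2}$. For the second we distinguish two regions.

If $\jy\le\tau^{-p}$, then $h\simeq\jy^{-1}$ and $S=o(\omega^K)\jy^{-1}$. So \eqref{eq:t2} bounds the second term by $o(N)\jy^{-5/2}$.

If $\jy\ge\tau^{-p}$, then $h\simeq\tau^p$ and
\[
S\lesssim\omega_0^K\jy^{-1}+\omega^K\jy^{-2}+\ell^{-K}\tau^p\lesssim NL^2\jy^{-2}.
\]
So the second term is $\lesssim\tau^{4p}S\lesssim\tau^2N\jy^{-2}$.
\end{proof}

\subsection{Conormality}

\begin{prop}\label{prop:conormal}
For all $k$, we have $|\partial^k\phi|\lesssim t^{-k-1/2}$ away from the solitons, and $|t^kD_j^k\phi|\lesssim t^{-2\nu}$ in $\D_j$. Moreover, there are parameters $(q,\xi)$ such that $\phi-Q_j\la t^{-2}\rho^{3/2}$ in $\D_j$.
\end{prop}

\begin{proof}
Fix $K\ge3$. For $\beta\ge0$ put $N_\beta=\tau^{-\beta}L^{-K-1/2}$. In a window, the bound $|\partial^K\phi|\lesssim t^{-K-1/2-\beta}$ reads $|\partial^K\Phi|\lesssim N_\beta$. Consider the two statements
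\begin{itemize}
\item[$(\mathrm O_\beta)$] for every $A\ge1$, we have $|\partial^K\phi|\lesssim_At^{-K-1/2-\beta}$ where $\rho\ge t|\log t|^{-A}$;
\item[$(\mathrm S_\beta)$] in every window, $n(s)\lesssim N_\beta$ for $|s|\le20\ell$.
\end{itemize}
By \eqref{eq:crude}, both hold for large $\beta$. We show that together they imply $(\mathrm O_{\beta'})$ and $(\mathrm S_{\beta'})$, where $\beta'=\max\{\beta-\kappa/(4K),0\}$.

\emph{Step 1: away from the cores.} Given $A$, let $\eta_j=\chi(r_j|\log t_j|^{A+3}/t_j)$. Put $F_j=\eta_j\phi^5$ and $F_0=\phi^5-\sum_j F_j$. By $(\mathrm O_\beta)$, \eqref{eq:LK} and Proposition~\ref{prop:point}, we have $\partial^KF_0\la(t^{4p-4}+1)t^{-K-1/2-\beta}$. Hence, in all of $\M$,
\begin{equation}\label{eq:F0}
G|\partial^KF_0|\lesssim t^{-K-1/2-\beta'} .
\end{equation}
We claim that also
\begin{equation}\label{eq:Fj}
|\partial^KGF_j|\lesssim t^{-K-1/2-\beta'}\qquad\text{where }r_j\ge t|\log t|^{-A}.
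\end{equation}
At such a point use the window with $\tau=t_j+r_j$. The point has coordinates $(s,x)$ with $s+|x|=O(1)$ and $|x|^{-1}\la L^{-1}$. The integral only samples $\mathcal B_\ell\cap\{|y|\le|x|/2\}$, where Lemma~\ref{lem:tame} applies with $N=N_\beta$. For a source $F$ supported there, differentiating the kernel gives
\[
\partial^KGF=\sum_{k\le K}\int c_k(x-y)\,\partial_s^kF(s+|x-y|,y)\dd y,
\]
with $c_k$ smooth away from $0$ and homogeneous of degree $k-K-1$.

First take $F=\eta_jQ_\theta^5$, so that $|\partial_s^kF|\lesssim\omega^k\jy^{-5}$. Replacing $x-y$ by $x$ costs $\la L^{-1}\omega^{K+1}$. Moreover, $\partial_s^k(\int F\dd y-4\pi q)\la\omega^kL^{-2}$. By \eqref{eq:t1}, the contribution of this source is
\[
\la L^{-1}(\omega_0^K+\omega^{K+1})=\frac N{L\omega_0}+\frac N{L\omega}.
\]
Next take $F=\eta_j(V+\mathcal V)\eps$, so that $|F|\lesssim h^5$. By \eqref{eq:LK} and \eqref{eq:t3}, its contribution is
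\[
\la L^{-1}\int_{|y|\le\ell}\Big(N\jy^{-5/2}+\tau^2N\jy^{-2}+L^{-K}h^5\Big)\dd y\lesssim N(L^{-1/2}+\tau^2).
\]
In view of \eqref{eq:om}, this proves \eqref{eq:Fj}, and with it $(\mathrm O_{\beta'})$.

\emph{Step 2: the incoming part.} Take $A=1$. The future cone of a point of the window meets the support of $\eta_j$ only where $\chi_\ell=1$. So $\In\Phi$ is the rescaling of
\[
\phi_{\rm free}+G[(1-\chi_\ell)F_0]+\sum_{k\ne j,\,k\ge1}GF_k .
\]
The cutoff $\chi_\ell$ does not depend on $s$. Hence \eqref{eq:F0} and \eqref{eq:Fj} give
\begin{equation}\label{eq:inc}
|\In\partial_s^K\Phi|\lesssim N_{\beta'}\qquad\text{for }|s|\le L/(2|\log\tau|).
\end{equation}

\emph{Step 3: the cores.} Suppose that $(\mathrm S_{\beta'})$ fails. Then $n(s)/N_{\beta'}\to\infty$ along a sequence of windows with $\tau\to0$ and times $|s|\le20\ell$. As long as some time within $20\ell$ of $s$ has more than twice the value of $n$, we move to it. By \eqref{eq:crude}, this stops after $O(|\log\tau|)$ moves. We reach a time $s_*=O(L|\log\tau|^{-2})$ such that $N:=n(s_*)\gg N_{\beta'}$ and $n\le2N$ for $|s-s_*|\le20\ell$.

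We apply Lemma~\ref{lem:liouville}, centred at $s_*$, to $b=\theta^{(K)}/N$ and $e=\partial_s^K\eps/N$. Thus $w=\partial_s^K(\Phi-R_\theta)/N$. Its hypotheses hold for the following reasons. By \eqref{eq:t1} and \eqref{eq:om}, $|b|\lesssim\omega^{-2}\le\ell^2$. The bound on $(\Box+V)w$ follows from \eqref{eq:two} and \eqref{eq:t3}. Finally, $\In w=o(1)$ by \eqref{eq:inc} and \eqref{eq:IR}. The lemma gives $n(s_*)/N\to0$, which is absurd.

\emph{Step 4: conclusion.} After finitely many steps we reach $\beta=0$, for every $K\ge3$. The first claim follows from $(\mathrm O_0)$ and \eqref{eq:LK}. Lemma~\ref{lem:tame} now applies with $\omega=L^{-1+3/(2K+4)}$. It gives $|\partial_s^K\Phi|\lesssim L^{-K+3/2}$ for $|y|\le2\ell$. Together with $(\mathrm O_0)$, this proves the second claim.

Let $q_j(\tau)$ and $\xi_j(\tau)$ be the unscaled charge and centre of $Q_{\theta(0)}$ in the window $(j,\tau)$. As a function of $\tau$, the vector $\langle\Phi(0),Y\rangle$ is bounded. By the second claim, all its $\tau\partial_\tau$ derivatives are $O(\tau^{-2\nu})$. By interpolation it lies in $\Oc(1)$, so $(q,\xi)$ are parameters. They do not depend on $K$. Letting $K\to\infty$ in \eqref{eq:t2} gives the last claim for $|y|\le2\ell$. In the rest of $\D_j$ it follows from Proposition~\ref{prop:point}.
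\end{proof}

\section{Necessity}\label{s:nec}

\begin{lemma}[Smooth background]\label{lem:back}
There is a solution $\psi$, smooth near the origin, such that
\begin{equation}\label{eq:exp}
\Big|\phi-\psi-\sum_j\big(Q_j+\Gamma_j[q_j]\big)\Big|\lesssim t^{p-1+\kappa}\qquad\text{in }\M .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: choice of $\psi$.} Suppose that a smooth solution $\psi$ satisfies
\begin{equation}\label{eq:gam}
|\phi-\psi|\lesssim t^p/\rho+t^\gamma,\qquad \min\{0,p-1\}\le\gamma\le p-1 .
\end{equation}
For the smallest $\gamma$ this holds with $\psi=0$. Put $F=\phi^5-\psi^5$. By Proposition~\ref{prop:conormal} and interpolation, $\phi-\psi\in\Oc(t^\gamma)$ away from the solitons. Hence $F\in\Oc(t^{\gamma-2+2\kappa})$ there. Lemma~\ref{lem:huygens}(a) and a Taylor expansion of the free wave give a wave polynomial $\mathsf p$ with
\[
\phi-\psi=\mathsf p+\Gl F+O(t^{\gamma+\kappa}).
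\]
We have $|F|\lesssim t^{5p}\rho^{-5}+t^p/\rho+t^\gamma$, so \eqref{eq:newton} gives $|\Gl F|\lesssim t^p/\rho+t^{\gamma+2}$. It follows that $\mathsf p$ has no terms of degree less than $\gamma$.

Let $\psi'$ be the local smooth solution with the same Cauchy data at $t=0$ as $\psi+\mathsf p$. Comparing Taylor series, $\psi'=\psi+\mathsf p+O(t^{\gamma+2})$ in $\M$. Thus $|\phi-\psi'|\lesssim t^p/\rho+t^{\gamma+\kappa}$. After finitely many steps \eqref{eq:gam} holds with $\gamma=p-1$. One more step gives a $\psi$ with
\[
|\phi-\psi|\lesssim t^p/\rho,\qquad \phi-\psi=\Gl[\phi^5-\psi^5]+O(t^{p-1+\kappa}).
\]

\emph{Step 2: reduction to the solitons.} In $\D_j$, the function $\eps_j=\phi-Q_j$ satisfies $|\eps_j-\psi|\lesssim|Q_j|$. So $|\phi^5-\psi^5-Q_j^5|\lesssim Q_j^4|\eps_j|+|Q_j|$ there. By Proposition~\ref{prop:conormal},
\[
\phi^5-\psi^5-\sum_j\chi_jQ_j^5\la t^{4p-2}\rho^{-5/2}+t^p/\rho\qquad\text{in }\M.
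\]
By \eqref{eq:newton}, this difference contributes $\la t^{3p-2}+t^{p+1}\lesssim t^{p-1+2\kappa}$.

\emph{Step 3: reduction to point charges.} Let $F=\chi_jQ_j^5$, so that $\Gl F=GF$. In the $j$-th frame,
\[
GF=Q_j+O(t^{5p-3})+\frac1{4\pi}\int\frac{F(t_j+|x_j-y|,y)-F(t_j,y)}{|x_j-y|}\dd y .
\]
As a function of $|x_j-y|$, the quotient has Lipschitz constant $\la t^{5p-2}(t^\nu+|y|)^{-5}$. So replacing $|x_j-y|$ by $r_j$ costs $\la t^{3p-2}$. Since $\int F\dd y=4\pi q_j+\Oc(\tau^{5p-2})$, we obtain $GF-Q_j-\Gamma_j[q_j]\la t^{3p-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, (a)$\Rightarrow$(b)]
The uniform convergence is part of Proposition~\ref{prop:point}, and \eqref{eq:outer} follows from \eqref{eq:exp} and \eqref{eq:tail}. The same two estimates give, in $\D_j$,
\[
\tilde v:=\phi-\psi-Q_j-\Gamma_j[q_j]-\Psi_j=O(t^{p-1+\kappa}).
\]

\emph{Charges.} At $\tau u_j$ we have $\phi-Q_j\la\tau^{3p-2}$, by Proposition~\ref{prop:conormal}. Therefore
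\begin{equation}\label{eq:dde}
q_j'(\tau)+(\psi+\Psi_j)(\tau u_j)=O(\tau^{p-1+\kappa}).
\end{equation}
Integrating over $[\tau,2\tau]$ and using $q_k=a_k\tau^p+o(\tau^p)$ gives
\[
\int_\tau^{2\tau}\big(\psi(\sigma u_j)+(M(p)a)_j\sigma^{p-1}\big)\dd\sigma=o(\tau^p).
\]
The integrand is a finite sum of powers of $\sigma$, up to $O(\sigma^p)$. So it must be $o(\sigma^{p-1})$, which is \eqref{eq:b1}. Now \eqref{eq:dde} gives $q_j'=pa_j\tau^{p-1}+o(\tau^{p-1})$ for all $j$. Hence $\nabla_j\Psi_j(\tau u_j)=f_j\tau^{p-2}+o(\tau^{p-2})$.

\emph{Centres.} By Proposition~\ref{prop:conormal} and interpolation, $t^2D_j^2\tilde v\la t^{p-1+\kappa}$. So Lemma~\ref{lem:force}(a) applies, and $\Pi_j[\phi]=0$. This gives
\begin{gather*}
m_*(\xi_j-\zeta_j\tau^\nu)''=4\pi q_j\Theta_j+o(\tau^{\nu-2}),\\
\Theta_j=\nabla_j\psi(\tau u_j)+\Big(f_j-\frac{m_*\nu(\nu-1)}{4\pi a_j}\zeta_j\Big)\tau^{p-2}.
\end{gather*}
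Again $\Theta_j$ is a finite sum of powers, up to $O(\tau^p)$. Suppose that one of its components had a leading power $\tau^k$ with $k\le p-2$. Then the second difference of $\xi_j-\zeta_j\tau^\nu$ at $\tau,2\tau,3\tau$ would have size $\gtrsim\tau^\nu$. This contradicts $\xi_j-\zeta_j\tau^\nu=o(\tau^\nu)$. Hence $\Theta_j=o(\tau^{p-2})$, which is \eqref{eq:b2}.
\end{proof}

\section{Admissible configurations}\label{s:config}

\begin{proof}[Proof of Corollary~\ref{cor:conj}]
If $p\notin\N$, then $p-1$ and $p-2$ are not integers. By Taylor's theorem, the coefficients in \eqref{eq:b1} and \eqref{eq:b2} must vanish. If they do vanish, then $\psi=0$ satisfies (b). This proves (i).

For (ii), the decay along rays and \eqref{eq:outer} show that $\psi$ has no Taylor terms of degree less than $p-1$. Its term $\psi_0$ of degree $p-1$ is then a wave polynomial, and \eqref{eq:b1} is the stated condition.

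Conversely, let $\psi$ be the local solution with the Cauchy data of $\psi_0$ at $t=0$. Then $\psi-\psi_0$ vanishes at the origin to order $p+1$. So \eqref{eq:b1} holds, and \eqref{eq:b2} holds if we define $\zeta_j$ by
\[
m_*\nu(\nu-1)\zeta_j=4\pi a_j\big(f_j+\nabla_j\psi_0(u_j)\big).
\]
The decay along rays follows from \eqref{eq:outer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
The criterion \eqref{eq:balance} is Corollary~\ref{cor:conj}(i). For fixed velocities, $\det M(p)$ is a finite sum of polynomials times real exponentials. It is asymptotic to $p^J$ as $p\to-\infty$, so it does not vanish identically. By Rolle's theorem it has finitely many real zeros.

\emph{Even exponents with $J\le p$.} Every polynomial in $t-x^3$ and $x^1+ix^2$ is annihilated by $\Box$. Let $w=(x^1+ix^2)/(t-x^3)$. If $w(u_j)=w(u_k)$, then the plane spanned by $u_j$ and $u_k$ contains $(1,0,0,1)$. That plane has only two null directions. So after a rotation the numbers $w(u_j)$ are distinct.

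By Lagrange interpolation, $\psi_0=\operatorname{Re}\big((t-x^3)^{p-1}h(w)\big)$ takes arbitrary values at the $u_j$, for a suitable polynomial $h$ of degree at most $J-1\le p-1$. Corollary~\ref{cor:conj}(ii) therefore applies to all charges.

\emph{The case $J\ge3$.} Let $g(d)=e^{pd}/\sinh d$. In hyperbolic space, place $u_1,\dots,u_{J-1}$ evenly on a circle of radius $r$. Place $u_J$ on the axis of the circle, at distance $d\ge r$ from each of them. For $a_1=\dots=a_{J-1}$, the system $M(p)a=0$ reads
\[
(p+S(r))a_1+g(d)a_J=0,\qquad (J-1)g(d)a_1+pa_J=0,
\]
where $S(r)=\sum_{1<k<J}g(d_{1k})\simeq1/r$ as $r\to0$. Its determinant is $p(p+S(r))-(J-1)g(d)^2$. This is negative if $r=d$ is small. Keeping that $d$ fixed, it becomes positive as $r\to0$. So it vanishes for some $r$, and a nonzero solution has $a_1\neq0$ and $a_J\ne0$. Corollary~\ref{cor:conj}(ii) applies with $\psi_0=0$.

\emph{The cases $J\le2$.} Even exponents were treated above, except for $J=2$ and $\nu=2$. In that case take $a_1=a_2$ and a constant $\psi_0$.

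Now let $\nu\notin2\N$. For $J=1$ we have $M(p)=p\neq0$, so no data are realised. For $J=2$, equation \eqref{eq:balance} has a solution exactly when $g(d_{12})=p$, and then $a_1=-a_2$. If $p<1$, then $g$ takes all positive values, so a solution exists. If $p\ge1$, then $e^{pd}>2\sinh(pd)\ge2p\sinh d$, so there is none.
\end{proof}

\end{document}
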